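\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\lev}{\mathsf{s}}

\begin{document}

\title[Semilinear waves without boundary convexity]{Partial data inverse problems for semilinear wave equations without boundary convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Dirichlet--to--Neumann map of the equation $\Box_gu+au^m=0$, $m\ge4$, given on an arbitrarily small neighborhood of a timelike curve in the boundary, determines the Lorentzian manifold and the coefficient $a$ in the causal diamond of the curve, up to the natural gauge. The metric may depend on time, and nothing is assumed about the shape of the boundary or about conjugate points. The proof rests on a Runge type theorem: solutions of the nonlinear equation generated near the curve span a dense subspace of the smooth functions on the diamond.
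\end{abstract}

\section{Introduction and statement of results}

Let $(M,g)$ be a smooth globally hyperbolic Lorentzian manifold of dimension $1+n$, $n\ge2$, with timelike boundary and a compact connected Cauchy surface. We call $(M,g)$ a \emph{spacetime}. By \cite{AFS} we may write
\[
M=\R\times N,\qquad g=-\beta\,dt^2+\kappa_t,
\]
where $N$ is a compact manifold with boundary, $\beta>0$, and the $\kappa_t$ are Riemannian metrics. We denote the interior by $M^\circ$ and put $\Box_g=\operatorname{div}\nabla$. The causal and chronological relations $\le$, $\ll$, and the sets $J^\pm$, $I^\pm$, are defined by curves in $M$, which may run along the boundary.

Fix an integer $m\ge4$ and a real nowhere vanishing $a\in C^\infty(M)$, and consider the problem
\begin{equation}\label{eq_bdy}
\begin{cases}
\Box_gu+au^m=0&\text{in } M,\\
u=f&\text{on }\p M,\\
u=0&\text{in the far past}.
\end{cases}
\end{equation}
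Let $\Gamma\subset\p M$ be a bounded open set. For small $f\in C_0^\infty(\Gamma)$ the problem has a unique solution up to any given time, see Appendix \ref{app}. The partial Dirichlet--to--Neumann map is $\Lambda^\Gamma_{g,a}f=\p_\nu u|_\Gamma$, where $\nu$ is the outer unit normal. To a future directed timelike curve $\mu:[0,1]\to M$ we associate the diamond
\[
\Omega=M^\circ\cap I^+(\mu(0))\cap I^-(\mu(1)).
\]

The inverse problem is to recover $(\Omega,g,a)$ from measurements made near $\mu$. We solve it with no geometric hypothesis.

\begin{thm}\label{thm_bdy}
Let $(M_j,g_j)$, $j=1,2$, be spacetimes of dimension $1+n$, let $m\ge4$, and let $a_j\in C^\infty(M_j)$ be real and nowhere vanishing. Let $\Gamma$ be a bounded open set common to $\p M_1$ and $\p M_2$, and let $\mu\subset\Gamma$ be timelike and future directed in both spacetimes. Suppose that $\Lambda^\Gamma_{g_1,a_1}f=\Lambda^\Gamma_{g_2,a_2}f$ for all small real $f\in C_0^\infty(\Gamma)$. Then there are a diffeomorphism $\Phi:\Omega_1\to\Omega_2$ and a positive $\alpha\in C^\infty(\Omega_1)$ such that
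\begin{equation}\label{eq_concl}
\Phi^*g_2=\alpha^{-\frac4{n-1}}g_1,\qquad \Phi^*a_2=\alpha^{\frac{n+3}{n-1}-m}a_1,\qquad \Box_{g_1}\alpha^{-1}=0.
\end{equation}
Near $\mu((0,1))$ both extend smoothly to $\Gamma$, where $\Phi=\mathrm{id}$, $\alpha=1$ and $d\alpha=0$. If $a_1=a_2=1$ and $(n,m)\ne(2,5)$, then $\Phi$ is an isometry.
\end{thm}

Next we consider interior measurements for the more general equation
\begin{equation}\label{eq_int}
\begin{cases}
\cP u:=\Box_gu+F(\cdot,u)=f&\text{in } M,\\
u=0&\text{on $\p M$ and in the far past},
\end{cases}
\qquad F(\cdot,u)=\sum_{k=1}^ma_ku^k.
\end{equation}
Here $m\ge4$, the $a_k\in C^\infty(M)$ are real, and $a_m$ vanishes nowhere. We write $u^f$ for the solution. Given two such equations, a \emph{gauge equivalence} between open sets $W_j\subset M_j$ consists of a diffeomorphism $\Phi:W_1\to W_2$ preserving the time orientation and a smooth $\alpha>0$ such that, for all smooth $w$,
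\begin{equation}\label{eq_gauge}
\Phi^*g_2=\alpha^{-\frac4{n-1}}g_1,\qquad \Phi^*(\cP_2w)=\alpha^{\frac{n+3}{n-1}}\cP_1(\alpha^{-1}\Phi^*w).
\end{equation}

\begin{thm}\label{thm_int}
Let two equations \eqref{eq_int} of degree $m\ge4$ be given on spacetimes $(M_j,g_j)$ of dimension $1+n$. Let $U$ be a bounded connected open set common to $M_1^\circ$ and $M_2^\circ$, and let $\mu\subset U$ be timelike and future directed in both. Suppose that $u_1^f|_U=u_2^f|_U$ for all small real $f\in C_0^\infty(U)$. Then there is a gauge equivalence $(\Phi,\alpha)$ from $\Omega_1$ onto $\Omega_2$. Moreover $U\cap\Omega_1=U\cap\Omega_2$, and on this set $\Phi=\mathrm{id}$ and $\alpha=1$.
\end{thm}

\begin{rem}
The closest earlier result is due to Hintz, Uhlmann and Zhai \cite{HUZ}. They obtained \eqref{eq_concl} for $n=3$ and $m=4$ from data on the whole boundary, assuming that the boundary is null-convex and that null geodesics have no conjugate points. They also showed that the gauge \eqref{eq_concl} is a true obstruction. Liu and Wang \cite{LW} treated partial data for a known metric, again with these two geometric assumptions, and left the recovery of the metric from partial data open. Theorem \ref{thm_bdy} settles this question for \eqref{eq_bdy} and removes both assumptions.
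\end{rem}

\begin{rem}
The data do not depend on what lies outside $J^+(\Gamma)\cap J^-(\Gamma)$, and this set shrinks to the closed diamond as $\Gamma$ shrinks to $\mu$. In this sense the region in Theorem \ref{thm_bdy} is optimal. Without convexity, $\Omega$ may contain shadows which are reached in time only by curves creeping along the boundary, and by no direct or reflected light ray.
\end{rem}

\begin{rem}
We use the derivatives $\p_u^mF$ and $\p_u^{m-1}F$, and both orders must be at least three. The cases $m=2,3$ and non-polynomial nonlinearities are not covered.
\end{rem}

We now describe the method. Kian, Krupchyk and Uhlmann \cite{KKU}, following \cite{DKSU}, solved partial data problems for quasilinear conductivity equations in three steps: higher order linearization, a local density result for products of solutions, and a passage from local to global by Runge approximation and connectedness. We adopt this scheme. Linear Runge approximation is unavailable here, since unique continuation fails for wave operators with smooth time dependent coefficients \cite{AB}. We replace it by the following nonlinear statement.

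\begin{thm}\label{thm_runge}
Consider \eqref{eq_int}. Let $\mu\subset M^\circ$, and let $U\subset M^\circ$ be a bounded open set containing $\mu((0,1))$. Let $f$ range over the small elements of $C_0^\infty(U)$.
\begin{itemize}
\item[(i)] The functions $u^f|_\Omega$ span a dense subspace of $C^\infty(\Omega)$.
\item[(ii)] Let $Y\subset\Omega$ be open, $h\in C_0^\infty(\Omega)$, and $w^f=\p_\varepsilon u^{f+\varepsilon h}|_{\varepsilon=0}$. If $w^f=0$ in $Y$ for all $f$, then $h=0$ in $\Omega\cap I^-(Y)$.
\end{itemize}
\end{thm}

The local density result says that products of harmonics travelling along one short light ray imitate an arbitrary source on that ray. Such a source emits rays in new directions. Iterating, we move the sources around obstacles, along a chain of rays each of which leaves the causal past of the observation before it can hit the boundary. To prove Theorem \ref{thm_int} we run the same chain in both spacetimes. Theorem \ref{thm_runge} prevents the second copy from meeting the boundary or a caustic.

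Several ingredients have precedents. The weights along a ray are a real phase version of the Jacobi weighted ray transform of Feizmohammadi and Oksanen \cite{FO1}. Harmonics along a ray were used in \cite{SS}. Artificial sources created by nonlinear interaction, and the use of earliest arrivals, go back to \cite{KLU}, and forces are generated through a nonlinearity in control theory \cite{AS}. Identifying points by the values of solutions is the Poisson embedding idea of \cite{LLS}.

Let us finally recall some related work. For linear waves, time independent metrics are determined by the boundary control method \cite{BK}, which extends to coefficients analytic in time \cite{Es}. Smooth time dependence has been treated under curvature or smallness conditions \cite{AFO}, \cite{ORS}. For nonlinear waves on manifolds without boundary we refer to \cite{KLU}, \cite{LUW}, \cite{FLO}, \cite{FO2}, \cite{CLZ}, and for light observation sets on a strictly null-convex boundary to \cite{HU}.

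Section \ref{sec_runge} contains the proof of Theorem \ref{thm_runge}. We prove Theorem \ref{thm_int} in Section \ref{sec_int} and deduce Theorem \ref{thm_bdy} in Section \ref{sec_bdy}. Appendix \ref{app} collects the facts on the forward problem.

\section{Proof of Theorem \ref{thm_runge}}\label{sec_runge}

We consider solutions for $t<T$, where $T>1+\sup_{U\cup\Omega}t$. Only a bounded time interval matters, so we assume that all coefficients are independent of $t$ for large $|t|$. We extend $g$ to $\R\times\tilde N$, where $\tilde N\supset N$ is closed, and take geodesics in this extension. Complex sources are allowed, and $u^f$ is holomorphic in $f$.

\subsection{Some facts about causality}

Let $|\cdot|$ be the norm of the metric $\beta^{-1}\kappa_t$. Causal curves are the Lipschitz curves $(t,x(t))$ in $M$ with $|\dot x|\le1$. We use the following standard facts, see \cite{AFS} and \cite[Chapters 10, 14]{ON}.
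\begin{itemize}
\item[(C1)] The relation $\le$ is closed and $\ll$ is open. If $p\le q\ll r$ or $p\ll q\le r$, then $p\ll r$. For compact $K\neq\emptyset$ there is a Lipschitz function $\tau$ on $N$ with $J^-(K)=\{t\le\tau(x)\}$ and $I^-(K)=\{t<\tau(x)\}$.
\item[(C2)] If a causal curve from $p$ to $q$ fails to be a null geodesic near some point of $M^\circ$, for instance because it has a corner there, then $p\ll q$.
\item[(C3)] Points $p\ll q$ of $M^\circ$ can be joined within $M^\circ$ by a timelike curve, and also by a future directed broken null geodesic.
\end{itemize}

\subsection{Local result}

Let $p\in M^\circ$, and let $y$ be coordinates centered at $p$ on the level set of $t$ through $p$. For $\xi\in\R^n\setminus0$ let $r\mapsto X(r,y,\xi)$ be the future directed null geodesic from $y$ whose initial velocity, viewed as a covector, restricts to $\xi\cdot dy$. Let $\cJ(r,y,\xi)\,dr\,dy$ be the pullback of the volume form under $(r,y)\mapsto X$, with $\cJ>0$ at $r=0$. We call a segment $X([0,R],y,\xi)$ \emph{regular} if it lies in $M^\circ\cap\{t<T\}$ and $\cJ\ne0$ on it. Near a regular segment, $(r,y)$ are coordinates, and $\varphi=\xi\cdot y$ solves the eikonal equation, with $\nabla\varphi=\p_r$ and $\Box_g\varphi=\p_r\log\cJ$.

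Fix $\eta\in\R^n$ not parallel to any of the $\xi$ considered. The solution of the eikonal equation with initial values
\begin{equation}\label{eq_phase}
\zeta\cdot y+\tfrac\sigma2(\eta\cdot y)^2
\end{equation}
has the rays $X(r,y,\xi)$ with $\xi=\zeta+\sigma(\eta\cdot y)\eta$. The Jacobian matrix of this family differs from the previous one by $\sigma$ times a matrix of rank at most one. Its Jacobian is therefore $\cJ(1+\sigma b)$, where $b=b(r,y,\xi)$ is smooth and vanishes at $r=0$.

We claim that $\p_rb>0$ on regular segments. Fix $(y_0,\xi)$, put $\psi=\eta\cdot(y-y_0)$, and let $\varphi_\sigma$ be the phase with initial values $\xi\cdot y+\sigma\psi^2/2$. The ray from $y_0$ does not depend on $\sigma$, and on it $\Box_g\varphi_\sigma=\p_r\log(\cJ(1+\sigma b))$. Differentiating the eikonal equation gives $\p_\sigma\varphi_\sigma|_{\sigma=0}=\psi^2/2$ in the coordinates $(r,y)$. Hence $\p_rb=g(\nabla\psi,\nabla\psi)$ on this ray. The vector $\nabla\psi$ is orthogonal to the null vector $\nabla\varphi_0$ and not parallel to it, so it is spacelike. This proves the claim, and we may use $b$ in place of $r$.

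Now let two equations \eqref{eq_int} be given. Suppose that a neighborhood $B\subset M_1^\circ$ of $p$ is identified with an open subset of $M_2^\circ$, preserving the metric and the time orientation. Using the same initial surface and the same $y,\xi,\eta$, we obtain $X_j,\cJ_j,b_j$ in $M_j$. Let $\phi_j$ be compactly supported distributions in $\Omega_j$. For a small pair $e=(h_1,h_2)$ with $h_j\in C_0^\infty(M_j^\circ)$, put $u_j=u_j^{h_j}$ and
\begin{equation}\label{eq_Psi}
\Psi(e)=\langle\phi_1,u_1\rangle-\langle\phi_2,u_2\rangle,\qquad \cE_B=\{(h,h):h\in C_0^\infty(B)\}.
\end{equation}
Write $F_j^{(k)}=\p_u^kF_j(\cdot,u_j)$ and $L_j=\Box_{g_j}+F_j^{(1)}$. Let $v_j$ be the distribution in $M_j^\circ$ which represents the differential of $h_j\mapsto\langle\phi_j,u_j\rangle$. Then $L_jv_j=\phi_j$ and $\supp v_j\subset J^-(\supp\phi_j)$, and $v_j$ is smooth if $\phi_j$ is. We consider
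\begin{equation}\label{eq_G}
G_{j,k}=F_j^{(k)}\,v_j\,\cJ_j^{1-k/2}/\p_rb_j
\end{equation}
as a distribution in the variables $(b,y,\xi)$. In the next statement it vanishes near the end of the segment, and we extend it by zero to larger $b$.

\begin{prop}\label{prop_local}
Suppose that for $(y,\xi)$ in an open set, with $y\in B$, the segments $X_j([0,R_j],y,\xi)$, $j=1,2$, are regular and end outside $J^-(\supp\phi_j)$. Let $k\in\{m-1,m\}$, let $e_1,\dots,e_l$ be pairs of sources, $l\ge0$, and put $\p=\p_{e_1}\cdots\p_{e_l}|_{e=0}$. Assume that
\begin{equation}\label{eq_H}
\p\,\p_{e'_1}\cdots\p_{e'_k}\Psi=0\quad\text{for all } e'_1,\dots,e'_k\in\cE_B.
\end{equation}
Then $\p G_{1,k}=\p G_{2,k}$ for $b>0$ and for these $(y,\xi)$.
\end{prop}

\begin{proof}
The statement is local in $(y,\xi)$. We first work in one spacetime and drop the index $j$. Let $\varphi$ be the phase \eqref{eq_phase}, with $\sigma$ small, in a thin tube $-\varepsilon\le r\le R$ around the segment. Choose a compact neighborhood $K$ of $\supp\phi$ such that $J^-(K)$ misses the end of the tube. With $A=(\cJ|_{r=0})^{1/2}(\cJ(1+\sigma b))^{-1/2}$ we have
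\begin{equation}\label{eq_wkb}
L(e^{i\lambda\omega\varphi}Ac)=e^{i\lambda\omega\varphi}\big(2i\lambda\omega A\,\p_rc+L(Ac)\big).
\end{equation}

We say that a family depending on $\lambda\to\infty$ has type $(\omega,d)$ if on $I^-(K)$ it agrees with $\lambda^de^{i\lambda\omega\varphi}A_\lambda+\rho_\lambda$. Here $A_\lambda$ is bounded in $C^\infty$ and has fixed compact support inside the tube, and $\rho_\lambda=O(\lambda^{-\infty})$ in $C^\infty$. Types add under multiplication.

If $\omega\ne0$, the forward Dirichlet solution operator of $L$ maps type $(\omega,d)$ to type $(\omega,d-1)$. Indeed, solve the transport equations given by \eqref{eq_wkb} successively, starting from $r=-\varepsilon$, sum asymptotically, and cut off near $r=R$. The error made by the cutoff is supported outside $J^-(K)$ and has no effect in $I^-(K)$. The remaining error is $O(\lambda^{-\infty})$ by the energy estimates.

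Let $\theta(r)$ vanish near $r=-\varepsilon$ and equal $1$ for $r\ge0$. Let $\chi_i(y)$, $1\le i\le k$, be supported in the tube, with $\chi_1=\chi$ arbitrary and the others equal to $1$ on $\supp\chi$. Put
\[
(\omega_1,\dots,\omega_k)=(1,\dots,1,1-k),\qquad h^{(i)}=2\sqrt{-1}\,\lambda\omega_i\,e^{\sqrt{-1}\lambda\omega_i\varphi}\theta'\chi_iA.
\]
For small $\varepsilon$ these sources are supported in $B$ and are the same in both spacetimes. The sum $\omega_I=\sum_{i\in I}\omega_i$ over a non-empty set $I$ vanishes only for $I=\{1,\dots,k\}$.

Let $w_I$ be the derivative of $u$ in the directions $h^{(i)}$, $i\in I$. Then $w_{\{i\}}$ has type $(\omega_i,0)$, with amplitude $\theta\chi_iA+O(\lambda^{-1})$ in $I^-(K)$. For $|I|\ge2$,
\[
Lw_I=-\sum_\pi F^{(|\pi|)}\prod_{I'\in\pi}w_{I'},
\]
the sum being over the partitions of $I$ into at least two blocks. By induction, $w_I$ has type $(\omega_I,-1)$ for $2\le|I|<k$. For $|I|=k$ the right hand side equals $-F^{(k)}\theta^k\chi A^k$ in $I^-(K)$, up to a family of type $(0,-1)$. Therefore
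\[
\lim_{\lambda\to\infty}\p_{h^{(1)}}\cdots\p_{h^{(k)}}\langle\phi,u\rangle=-\int F^{(k)}v\,\theta^k\chi\,(\cJ|_{r=0})^{k/2}\big(\cJ(1+\sigma b)\big)^{1-k/2}dr\,dy,
\]
where the integral is a distributional pairing. The convergence is uniform for $e=\sum\varepsilon_ie_i$ with $(\varepsilon_i)$ in a small polydisc. By Cauchy's formula it commutes with $\p$.

We subtract these formulas for the two spacetimes and use \eqref{eq_H}. For $r\le0$ we have $b_1=b_2$ and $\cJ_1=\cJ_2$, so $\theta$ and $\cJ|_{r=0}$ are the same functions of $(b,y,\xi)$ in both. We let $\chi$ depend on $\zeta$ and integrate in $\zeta$. Since $(y,\zeta)\mapsto(y,\xi)$ is a diffeomorphism, we get
\[
\int\p(G_{1,k}-G_{2,k})\,\theta^k(1+\sigma b)^{1-k/2}\chi(y,\xi)\,db\,dy\,d\xi=0
\]
for all test functions $\chi$ and all small $\sigma$. As $k\ge3$, no Taylor coefficient of $(1+s)^{1-k/2}$ vanishes. So the distribution $\p(G_{1,k}-G_{2,k})\theta^k$, which is compactly supported in $b$, annihilates $b^i\chi(y,\xi)$ for every $i\ge0$. It is therefore zero.
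\end{proof}

The next lemma converts this into a way of moving sources. We say that $\Psi$ is \emph{flat} on a linear space $\cE$ of sources if its Taylor series at $0$ vanishes on $\cE$.

\begin{lem}\label{lem_flat}
Let $\cE\supset\cE_B$ and $\cE'$ be linear spaces of sources. Suppose that, for every choice of $e_1,\dots,e_l$, condition \eqref{eq_H} with $k=m$ implies $\p\p_{e'}\Psi=0$ for all $e'\in\cE'$. If $\Psi$ is flat on $\cE$, then it is flat on $\cE+\cE'$. The same holds for $\p_{e_0}\Psi$, for any fixed $e_0$.
\end{lem}

\begin{proof}
Consider the derivatives at $0$ in $i$ directions from $\cE'$ and any number of directions from $\cE$. If they all vanish, then \eqref{eq_H} holds whenever $\p$ is such a derivative. So those with $i+1$ directions from $\cE'$ vanish, and we conclude by induction. An additional direction $e_0$ does not affect the argument.
\end{proof}

\subsection{Chains of light rays}

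When parametrized by $t$, null geodesics are the projections of the Hamiltonian flow of $H(t,x,\xi)=|\xi|$. In a boundary chart with $N=\{x^n\ge0\}$, put
\[
\vartheta=\frac{\langle\xi,dx^n\rangle}{|\xi|\,|dx^n|},\qquad\text{so that}\quad \dot x^n=|dx^n|\,\vartheta,\quad \p^2_{\xi_n}H=\frac{|dx^n|^2(1-\vartheta^2)}{|\xi|}.
\]
We call the replacement of $\xi$ by $\xi+s\,dx^n$, $s\ge0$, an \emph{upward tilt}. It increases $\vartheta$. For the flow started at time $t_0$ with $|\xi|=1$ we have $\p x^n/\p\xi_n=(t-t_0)\p_{\xi_n}^2H+O((t-t_0)^2)$.

Using a fixed finite atlas, we choose $\delta_0<1$ so small that the following holds for null geodesics of duration at most $\delta_0$. First, $\cJ\ne0$ on them. Second, in a boundary chart $\vartheta$ varies by at most $1/8$ along them. Third,
\begin{itemize}
\item[(T)] as long as $|\vartheta|\le1/2$ at the initial point, tilting upward there increases $x^n$ at all later times.
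\end{itemize}

A \emph{ray} is a future directed null geodesic segment in $M^\circ$ of duration less than $\delta_0$. Let $K\subset\Omega$ be compact and non-empty. A ray is \emph{escaping} if it ends outside $D=J^-(K)$. Put $\mathcal R_0=U$, and let $\mathcal R_{i+1}$ consist of the points, other than endpoints, of the escaping rays which start in $\mathcal R_i$. These sets are open, since a small perturbation of an escaping ray is escaping. Put $\mathcal R=\bigcup_i\mathcal R_i$.

\begin{prop}\label{prop_chain}
We have $\mathcal R\cap K\ne\emptyset$.
\end{prop}

\begin{proof}
Let $\Sigma=D\setminus I^-(K)$ be the graph of $\tau$. Since $\mu(0)\in I^-(K)$ and $\mu(1)\notin D$, the set $\Sigma$ meets $U$. Put $t^*=\sup\{t(p):p\in\mathcal R\cap\Sigma\}$, and suppose that $\mathcal R\cap K=\emptyset$.

\emph{Step 1. No ray starting in $\mathcal R$ ends on $\Sigma$ at a time later than $t^*$.} Suppose that such a ray ends at $q$, and extend it slightly. If the extension leaves $D$, then $q\in\mathcal R$, contrary to the definition of $t^*$. Otherwise the extension lies in $\Sigma$ by (C1). Take a point $q'$ inside the extension, and a ray through $q'$ in a slightly different direction, still starting in $\mathcal R$. It leaves $D$ immediately after $q'$, for otherwise (C2) gives $q\in I^-(K)$. So $q'\in\mathcal R\cap\Sigma$, again a contradiction.

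\emph{Step 2. Reduction to a boundary chart.} Choose $\delta_1<\delta_0/3$ so small that causal curves through points of $K$ stay away from $\p M$ for time $2\delta_1$ in both directions. Put $t_1=t^*+\delta_1$. Take $p\in\mathcal R\cap\Sigma$ with $t(p)>t^*-\delta_1$, and a causal curve $\ell$, parametrized by $t$, from $p$ to a point $z\in K$. It lies in $\Sigma$, and by (C2) it is a null geodesic wherever it is in $M^\circ$.

Moving $p$ slightly forward along $\ell$, we may assume that $\ell$ also extends before $p$ in $\Sigma$. By (C2), every null geodesic from $p$ not tangent to $\ell$ then leaves $D$ immediately. Put $t_0=t(p)$.

If $t(z)<t_1$, then $\ell$ extends to a ray from $p$ ending at time $t_1$. This ray is either escaping, so that $z\in\mathcal R$, or it ends on $\Sigma$. Both are impossible, so $t(z)\ge t_1$. By Step 1, $\ell([t_0,t_1])$ meets $\p M$, and we may work in a boundary chart.

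\emph{Step 3. An extremal polygon.} Choose $\vartheta_*\in\{1/4,1/2\}$ different from the value of $\vartheta$ for $\ell$ at $p$. By compactness, $p$ has a neighborhood $V\subset\mathcal R$, at positive distance from $\p M$, with the following property. Every null geodesic starting in $V$ at time $t_0$ with $\vartheta=\vartheta_*$ leaves $D$ before time $(t_0+t_1)/2$ and before meeting $\p M$.

Let $x_\pm$ be the spatial positions of $\ell(t_0\pm s)$. We take $s>0$ so small that $(t_0,x)\in V$ whenever $x$ is at least as close to $x_-$ as $x_+$ is, in the Euclidean distance of the chart. Then $(t_0,x_-)\notin D$ and $(t_0,x_+)\ll\ell(t_1)$. Choose $q\in\Sigma\cap M^\circ$ so close to $\ell(t_1)$ that $(t_0,x_+)\ll q$, that $t(q)>\max(t^*,(t_0+t_1)/2)$, and that $t(q)<t_0+\delta_0$. Join $(t_0,x_+)$ to $q$ by a timelike curve in $M^\circ$. Let $\varepsilon>0$ be smaller than the infimum of $x^n$ over this curve and over $V$.

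Divide $[t_0,t(q)]$ into $l$ intervals of length $\delta$, much smaller than $\varepsilon$. Consider all sequences $p_i=(t_0+i\delta,x_i)$, $0\le i\le l$, with
\[
p_l=q,\qquad x_i^n\ge\varepsilon,\qquad Q(p_i,p_{i+1})\le0.
\]
Here $Q(p,p')$ is the Lorentzian square of $\exp_p^{-1}p'$, so the sides $p_ip_{i+1}$ are causal geodesics. They lie in $M^\circ$. The set of these sequences is compact, and it contains one with $x_0=x_+$. We minimize the Euclidean distance from $x_0$ to $x_-$. At a minimizer $p_0\in V$, and $x_0\ne x_-$ because $p_0\le q\in D$.

We apply the Fritz John multiplier rule. Let $\xi_i^-$ and $\xi_i^+$ be the spatial covectors of the incoming and outgoing sides at $p_i$, as given by the derivatives of $Q$. There are numbers $\lambda_0,c_i,d_i\ge0$, not all zero, with
\[
c_0\xi_0^+=\lambda_0(x_0-x_-),\qquad c_{i-1}\xi_i^-=c_i\xi_i^++d_i\,dx^n\quad(0<i<l).
\]
Here $c_i>0$ only if the side $p_ip_{i+1}$ is null, and $d_i>0$ only if $x_i^n=\varepsilon$.

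If $c_i=0<c_{i-1}$, then $d_i>0$ and the incoming side has $\vartheta=1$ at $p_i$. This forces $x_{i-1}^n<\varepsilon$, which is impossible. Likewise $c_{i-1}=0<c_i$ forces $x_{i+1}^n<\varepsilon$. If all $c_i$ vanish, then all multipliers vanish. Hence all $c_i>0$ and all sides are null.

At a corner we have $x_i^n=\varepsilon$, and the incoming direction is an upward tilt of the outgoing one. The neighboring vertices have $x^n\ge\varepsilon$, so $-C\delta\le\vartheta^+\le\vartheta^-\le C\delta$. For small $\delta$, all directions between the two therefore satisfy $|\vartheta|\le1/16$.

\emph{Step 4. Conclusion.} Discard the inner vertices which are not corners, and renumber. At least one corner remains, by Step 1. Let $\gamma_i$ be the side starting at $p_i$, continued up to time $t(q)$. The last one ends at $q$ and lies in $M^\circ$. By (T) and downward induction, every $\gamma_i$ lies in $M^\circ$. So does every geodesic in the family of tilts at $p_i$ which joins $\gamma_i$ to $\gamma_{i-1}$, up to time $t(q)$.

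By Step 1, in a continuous family of rays starting in $\mathcal R$ and ending at time $t(q)$, either all rays are escaping or none is. The ray $\gamma_0$ has $|\vartheta|<1/4$ at $p_0$. Tilt it upward until $\vartheta=\vartheta_*$. By (T) this gives a family of rays, and the last one is escaping by the choice of $V$. So $\gamma_0$ is escaping and $p_1\in\mathcal R$. The family at $p_1$ then shows that $\gamma_1$ is escaping, so $p_2\in\mathcal R$, and so on. Thus the last side is escaping. But it ends at $q\in D$, a contradiction.
\end{proof}

For $K=\{z\}$ we obtain points $p_0\in U,\ p_1,\dots,p_l=z$, where each $p_i$, $i\geq1$, lies inside an escaping ray starting at $p_{i-1}$. We call this a \emph{chain} to $z$. If $z\in U$ we use a short ray in $U$ through $z$, so that $l\ge1$ in all cases. By (C1), the rays of a chain also end outside $J^-(\overline W)$ for a small neighborhood $W$ of $z$.

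\subsection{From local to global results}

We apply Proposition \ref{prop_local} with two copies of the same equation, with $\phi_1=\phi$ and $\phi_2=0$. Since $a_m\ne0$, its conclusion for $k=m$ is that $\p v=0$ along the ray. By Lemma \ref{lem_flat}, flatness on $\cE_U+\cE_B$ passes from a neighborhood $B$ of the initial point of an escaping ray to a neighborhood of any inner point of it.

(i) Suppose that a distribution $\phi$ with compact support $K\ne\emptyset$ in $\Omega$ annihilates all $u^f$. Then $\Psi$ is flat on $\cE_U$. By Proposition \ref{prop_chain} it is flat on $\cE_B$ for a neighborhood $B$ of some point of $K$. Thus $v=0$ in $B$ for $e=0$, and $\phi=Lv=0$ in $B$, a contradiction. The Hahn--Banach theorem gives (i).

(ii) Let $Z\supset Y$ be the largest open subset of $\Omega$ on which all $w^f$ vanish. We claim that $z\in Z$ if $z\in\Omega$ is the initial point of a ray whose other points lie in $Z$.

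Take a chain to $z$, a neighborhood $W$ as above, and $\phi\in C_0^\infty(W\cap Z)$. The derivative $\p_h\Psi$ is flat on $\cE_U$, hence on $\cE_U+\cE_B$ for a neighborhood $B$ of $p_{l-1}$. Apply Proposition \ref{prop_local} to the last ray, with $k=m$ and $k=m-1$. In a neighborhood of $z$ independent of $\phi$, and for all small $f$, we get
\[
\p_hv=0,\qquad \p_h(F^{(m-1)}v)=0.
\]
Since $\p_hF^{(m-1)}=m!\,a_mw^f$, it follows that $w^fv=0$ there.

If $z'$ is close to $z$, some ray from $z'$ meets $W\cap Z$. The forward fundamental solution of $L$ with pole at $z'$ is singular along this ray, by propagation of singularities. So it does not vanish in $W\cap Z$, which means that $v(z')\ne0$ for $f=0$ and some $\phi$. By analyticity in $f$ we get $w^f(z')=0$ for all $f$. This proves the claim.

By (C3), any point of $\Omega\cap I^-(Y)$ is joined to $Y$ by a broken null geodesic in $\Omega$. By the claim this curve has no last point outside $Z$, so it lies in $Z$. Hence $h=Lw^f=0$ in $\Omega\cap I^-(Y)$. The proof of Theorem \ref{thm_runge} is complete. \qed

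We record the two consequences that will be used.
\begin{itemize}
\item[(R1)] For distinct $p,p'\in\Omega$, the functions $f\mapsto u^f(p)$ and $f\mapsto u^f(p')$ are linearly independent. In particular, neither vanishes identically.
\item[(R2)] Let $Y\subset\Omega$ be open. The functions $v$ obtained from all $\phi\in C_0^\infty(Y)$ and all small $f\in C_0^\infty(U)$ do not all vanish on any non-empty open subset of $\Omega\cap I^-(Y)$.
\end{itemize}
The second follows from (ii), since $\langle v,h\rangle=\langle\phi,w^f\rangle$.

\section{Proof of Theorem \ref{thm_int}}\label{sec_int}

By holomorphy, the hypothesis also holds for small complex $f$. If $w\in C_0^\infty(U)$ is small and $f=\cP_1w$, then $u_1^f=w$, so $\cP_2w=f$. Hence the two equations coincide in $U$, and $u_2^f=w$ as well.

Let $O$ be the set of points of $\Omega_1$ near which there is a gauge equivalence $(\Phi,\alpha)$, with image in $\Omega_2$, such that
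\begin{equation}\label{eq_ident}
u_2^f\circ\Phi=\alpha u_1^f\quad\text{for all small } f\in C_0^\infty(U).
\end{equation}
By (R1) in $M_2$, the values $\Phi(p)$ and $\alpha(p)$ are determined by \eqref{eq_ident}. So $(\Phi,\alpha)$ is well defined on the open set $O$. By (R1) in $M_1$, the map $\Phi$ is injective. Testing \eqref{eq_ident} with the solutions $w$ above, we see that
\begin{equation}\label{eq_onU}
\text{if \eqref{eq_ident} holds at $p$, and $p\in U$ or $\Phi(p)\in U$, then $\Phi(p)=p$, $\alpha(p)=1$.}
\end{equation}
Let $U_0$ be the set of inner points of timelike curves in $U$ from $\mu(0)$ to $\mu(1)$. It is open, and $\mu((0,1))\subset U_0\subset O$.

For open $B\subset O$ we now write $\cE_B$ for the space of pairs $(h_1,h_2)$, supported in $B$ and $\Phi(B)$, with $\Phi^*h_2=\alpha^{(n+3)/(n-1)}h_1$. Recall that for any smooth $\alpha>0$,
\begin{equation}\label{eq_conf}
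\Box_{\alpha^{-4/(n-1)}g}(\alpha w)=\alpha^{\frac{n+3}{n-1}}\big(\Box_g-\alpha\Box_g\alpha^{-1}\big)w.
\end{equation}
So the class \eqref{eq_int} is invariant under changes of gauge. By a global change of gauge in $M_2$ we can arrange that $\alpha=1$ near any given compact subset of $O$. There the two equations coincide, and $\cE_B$ is the space in \eqref{eq_Psi}. All the notions below are covariant under such changes.

\subsection{Local result}

Fix a future directed timelike curve $c_1:[0,1]\to M_1$ with $c_1(0)=\mu(0)$ and $c_1((0,1])\subset O$. Put $c_2=\Phi\circ c_1$. By \eqref{eq_onU}, this timelike curve also starts at $\mu(0)$. Define the \emph{level} of $p\in M_j$ by
\[
\lev_j(p)=\inf\{s:p\ll c_j(s)\},
\]
with $\lev_j(p)=1$ if there is no such $s$. For $0<s<1$ we have $\{\lev_j<s\}=I^-(c_j(s))$ and $\{\lev_j\le s\}=J^-(c_j(s))$. So $\lev_j$ is continuous and non-decreasing along causal curves, and it is positive on $\Omega_j$.

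An \emph{observation below level $s$} is a pair $\phi_j\in C_0^\infty(\Omega_j\cap\{\lev_j<s\})$, $j=1,2$, for which $\Psi$ is flat on $\cE_U$. By \eqref{eq_ident}, any test function supported in a small neighborhood of $c_j(s')$, $0<s'<s$, is the $j$th member of such a pair. Hence (R2) gives, for $j=1,2$:
\begin{itemize}
\item[(V)] the functions $v_j$ obtained from observations below level $s$ and small $f\in C_0^\infty(U)$ do not all vanish on any non-empty open subset of $\Omega_j\cap\{\lev_j<s\}$.
\end{itemize}
We call an open set $B\subset O$ \emph{free} if $\Psi$ is flat on $\cE_U+\cE_B$ for every observation below level $1$. Clearly $U_0$ is free.

\begin{prop}\label{prop_ext}
Let $\gamma$ be a ray in $M_1$ which starts in a free set $B$ and ends outside $J^-(c_1(1))$. Then every point of $\gamma$ in $I^-(c_1(1))$ has a free neighborhood. In particular, it belongs to $O$.
\end{prop}

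\begin{proof}
We may assume that the initial point has level less than $1$. We shrink $B$, arrange that $\alpha=1$ in $B$, and use the notation of Proposition \ref{prop_local}. We consider only $(y,\xi)$ so close to the initial data of $\gamma$ that $X_1([0,R_1],y,\xi)$ is a regular ray with the same properties as $\gamma$.

Call a triple $(r,y,\xi)$, $0\le r\leq R_1$, \emph{matched} if $q_1=X_1(r,y,\xi)$ has level less than $1$ and there is $r_2$ such that
\[
X_2([0,r_2],y,\xi)\text{ is regular},\qquad b_2(r_2,y,\xi)=b_1(r,y,\xi).
\]
We then put $q_2=X_2(r_2,y,\xi)$. Being matched is an open condition, and it holds for small $r$. Since $\p_rb_j>0$, the map $(r,y,\xi)\mapsto(r_2,y,\xi)$ is a local diffeomorphism.

\emph{Step 1. For every matched triple and all small $f$,}
\begin{equation}\label{eq_match}
\lev_1(q_1)=\lev_2(q_2),\qquad \cJ_1^{1/2}u_1^f(q_1)=\cJ_2^{1/2}u_2^f(q_2).
\end{equation}
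By continuity we may assume that $r>0$. Suppose that $\lev_1(q_1)<s<\lev_2(q_2)$. For observations below level $s$, Proposition \ref{prop_local} applies near $(y,\xi)$, with $R_2$ slightly larger than $r_2$. Since $v_2=0$ near $q_2$, it gives $v_1=0$ near $q_1$, contrary to (V). Hence $\lev_2(q_2)\le\lev_1(q_1)<1$, and in particular $q_2\in\Omega_2$.

For the rest of \eqref{eq_match}, assume first that there is $R_2>r_2$ such that
\begin{equation}\label{eq_good}
X_2([0,R_2],y,\xi)\text{ is regular},\qquad \lev_2(X_2(R_2,y,\xi))>\lev_2(q_2).
\end{equation}
Let $s$ lie strictly between these two levels. For observations below level $s$, Proposition \ref{prop_local} gives $G_{1,k}=G_{2,k}$ near our triple, for $k=m-1,m$ and all small $f$.

By (V) there are matched triples arbitrarily close to ours, with points $q_1',q_2'$, at which $v_2(q_2')$ is not identically zero in $f$ for some such observation. The identity for $k=m$ shows that the same is true of $v_1(q_1')$. Thus $\lev_1(q_1')<s$. Dividing the two identities, and using analyticity in $f$, we find that
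\[
\frac{G_{j,m-1}}{G_{j,m}}=\cJ_j^{1/2}\Big(u_j^f+\frac{a_{j,m-1}}{m\,a_{j,m}}\Big)(q_j')
\]
is independent of $j$. Subtracting the value at $f=0$ gives the second identity in \eqref{eq_match} at these triples. Letting $q_j'\to q_j$ and then $s\downarrow\lev_2(q_2)$, we obtain \eqref{eq_match}.

It remains to check that the triples satisfying \eqref{eq_good} are dense among the matched ones. If \eqref{eq_good} fails, then $\lev_2$ is constant on a piece of the geodesic following $q_2$. Take a point $q'\ne q_2$ on this piece, close to $q_2$, and a null geodesic through $q'$ in a slightly different direction. By (C2), the level increases strictly along it after $q'$. This gives a matched triple satisfying \eqref{eq_good}, arbitrarily close to the given one.

\emph{Step 2. Every triple with $\lev_1(q_1)<1$ is matched.} For fixed $(y,\xi)$ the matched values of $r$ form an interval $[0,r')$. Suppose that $q_1'=X_1(r',y,\xi)$ has level less than $1$, so that $q_1'\in\Omega_1$. By Step 1, the points $q_2$ remain in $J^-(c_2(1))$ as $r\uparrow r'$. Hence $r_2$ has a finite limit $r_2'$, and $q_2$ tends to a point $q_2'\in M_2$.

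The second identity in \eqref{eq_match} passes to the limit. By (R1), its left hand side is then non-zero for some $f$. Therefore $\cJ_2(r_2',y,\xi)\ne0$ and $u_2^f(q_2')\neq0$. The Dirichlet condition gives $q_2'\notin\p M_2$. So $r'$ is matched, a contradiction.

\emph{Step 3. The points $q_1$ belong to $O$.} For fixed $\xi$, the map $\Phi:q_1\mapsto q_2$ is a local diffeomorphism into $\Omega_2$. It satisfies \eqref{eq_ident} with $\alpha=(\cJ_1/\cJ_2)^{1/2}$. By (R1), neither $\Phi$ nor $\alpha$ depends on $\xi$. So at each point $\Phi$ maps an open set of future null directions to future null directions. Hence it preserves the time orientation, and $\Phi^*g_2=\varrho g_1$ with $\varrho>0$.

The phases $\varphi=\xi\cdot y$ correspond under $\Phi$, and $\cJ_j^{-1}\nabla\varphi$ is divergence free for $g_j$. It follows that $\varrho^{(n-1)/2}\cJ_1/\cJ_2$ is constant along the rays. It equals $1$ at $r=0$, so $\varrho=\alpha^{-4/(n-1)}$.

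By \eqref{eq_conf}, the second equation, transferred by $(\Phi,\alpha)$, has the form $\Box_{g_1}w+\tilde F(\cdot,w)$, with $\tilde F$ a polynomial in $w$. By \eqref{eq_ident} and \eqref{eq_onU}, the function $u_1^f$ solves it with source $f$. Thus $\tilde F(q_1,u_1^f(q_1))=F_1(q_1,u_1^f(q_1))$ for all small $f$. By (R1), the values $u_1^f(q_1)$ fill a neighborhood of $0$. So $\tilde F=F_1$, and $(\Phi,\alpha)$ is a gauge equivalence.

\emph{Step 4. Freeness.} Let $B'$ be a small neighborhood of the given point of $\gamma$, covered by matched triples with $r>0$. An observation below level $1$ has compact supports, so it is below some level $s<1$. On any of our rays through $B'$, choose a later point with level in $(s,1)$. By Steps 1 and 2, the corresponding segment in $M_2$ is regular and ends at the same level. Hence Proposition \ref{prop_local} applies.

Change the gauge so that $\alpha=1$ near this segment. Then $\cJ_j$, $b_j$ and $a_{j,m}$ are independent of $j$ there. So \eqref{eq_H} with $k=m$ implies $\p v_1=\p v_2\circ\Phi$ along the segment. As the ray through $B'$ was arbitrary, this means that $\p\p_{e'}\Psi=0$ for all $e'\in\cE_{B'}$. Lemma \ref{lem_flat}, with $\cE=\cE_U+\cE_B$ and $\cE'=\cE_{B'}$, shows that $B'$ is free.
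\end{proof}

\subsection{From local to global results}

Let $O^*$ be the set of endpoints of future directed timelike curves which start at $\mu(0)$ and afterwards lie in $O$. It is open and contains $U_0$. We claim that $z\in O^*$ if $z\in\Omega_1$ is a limit of points of $O^*\cap I^+(z)$.

Apply Proposition \ref{prop_chain} with $U_0$ in place of $U$, to get a chain $p_0,\dots,p_l=z$ with $p_0\in U_0$. Choose $z'\in O^*\cap I^+(z)$ so close to $z$ that all rays of the chain end outside $J^-(z')$. Let $c_1$ be a timelike curve from $\mu(0)$ to $z'$ as in the definition of $O^*$. We have $p_i\le z\ll z'$ for all $i$. Applying Proposition \ref{prop_ext} to the rays in turn, we find that each $p_i$ has a free neighborhood, and that the broken geodesic from $p_0$ to $z$ lies in $O$. Together with a timelike curve in $U_0$ from $\mu(0)$ to $p_0$, it can be deformed within the open set $O$ to a timelike curve with the same endpoints. So $z\in O^*$, as claimed.

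By (C3), any point of $\Omega_1$ is joined to a point of $\mu((0,1))$ by a future directed timelike curve in $\Omega_1$. By the claim this curve has no last point outside $O^*$. Hence $O=\Omega_1$. Exchanging the two spacetimes and using (R1), we see that $\Phi$ is onto $\Omega_2$. The last assertion of Theorem \ref{thm_int} follows from \eqref{eq_onU}. \qed

\section{Proof of Theorem \ref{thm_bdy}}\label{sec_bdy}

We first determine the coefficients to infinite order on $\Gamma$. The first linearization of $\Lambda^\Gamma_{g_j,a_j}$ is the partial Dirichlet--to--Neumann map of $\Box_{g_j}$. By \cite[Theorem 2.2]{HUZ}, which is adapted from \cite{SY}, equality of the linear maps implies that $g_1$ and $g_2$ have the same Taylor series at the boundary, in boundary normal coordinates $(x',x^n)$. The proof there uses only Dirichlet and Neumann data near the point in question, and no convexity. It therefore applies on $\Gamma$.

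For the coefficients $a_j$, the $m$th linearization and Green's formula give
\begin{equation}\label{eq_green}
\int_\Gamma f_0\,\p_{f}^m\Lambda^\Gamma_{g_j,a_j}(0)\,dS=-m!\int_{M_j}a_j\,w_0\,w^m\,dV.
\end{equation}
Here $w$ and $w_0$ are the forward and backward solutions of $\Box_{g_j}w=0$ with Dirichlet data $f$ and $f_0$.

Near a point of $\Gamma$, choose a spacelike covector $\xi'$ on $\p M_j$ and a real cutoff $\chi_0(x')$. We solve the eikonal and transport equations in Taylor series at $x^n=0$, with
\[
\varphi=x'\cdot\xi'+i|\xi'|_gx^n+O((x^n)^2).
\]
This gives functions $W_\lambda=e^{i\lambda\varphi}A_\lambda$, supported near the point, with $A_\lambda=\chi_0$ on the boundary and $\Box_{g_j}W_\lambda=O(\lambda^{-\infty})$ for both $j$. By the energy estimates, the forward and backward solutions with the same boundary values differ from $W_\lambda$ by $O(\lambda^{-\infty})$. Using the boundary values of $W_\lambda$ and $\overline{W_{m\lambda}}$ in \eqref{eq_green}, we get
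\[
\int(a_1-a_2)\,e^{-2m\lambda\operatorname{Im}\varphi}A_\lambda^m\overline{A_{m\lambda}}\,dV=O(\lambda^{-\infty}).
\]
If $a_1-a_2=(x^n)^ld(x')+O((x^n)^{l+1})$, the term of order $\lambda^{-l-1}$ gives $\int d\,\chi_0^{m+1}|\xi'|_g^{-l-1}dS=0$ for all $\chi_0$. So $d=0$. By induction on $l$, the functions $a_1$ and $a_2$ have the same Taylor series on $\Gamma$.

Now choose $0\le\chi\in C_0^\infty(\Gamma)$ such that $\{\chi>0\}$ is connected and contains $\mu$. Attach to both manifolds the closure of
\[
U=\{-\varepsilon\chi(x')<x^n<0\},
\]
with a common smooth extension of the metric and of the coefficient $a$. For small $\varepsilon$, the resulting manifold $\tilde M_j$ is the image of $M_j$ under a diffeomorphism which is $C^1$-close to the identity and equals it outside a compact set. So its boundary is timelike, $t$ remains a proper temporal function, and $a_j$ vanishes nowhere. Thus $\tilde M_j$ is a spacetime.

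Let $f\in C_0^\infty(U)$ be small and real, and let $\tilde u_j$ solve \eqref{eq_int} in $\tilde M_j$ with $F_j=a_ju^m$. The trace of $\tilde u_1$ on $\p M_1$ is small and supported in $\supp\chi$. Let $u_2$ solve \eqref{eq_bdy} in $M_2$ with this Dirichlet value. By hypothesis, $u_2$ and $\tilde u_1$ have the same Cauchy data on $\Gamma$. Hence $u_2$ in $M_2$ and $\tilde u_1$ in $U$ fit together to a solution in $\tilde M_2$. By uniqueness, $\tilde u_1=\tilde u_2$ in $U$.

Extend $\mu$ slightly at both ends and push it into $U$. This gives a timelike curve $\tilde\mu\subset U$ whose diamonds $\tilde\Omega_j$ contain $\mu$ and $\Omega_j$. Theorem \ref{thm_int} provides a gauge equivalence from $\tilde\Omega_1$ onto $\tilde\Omega_2$ which is the identity on $U\cap\tilde\Omega_1=U\cap\tilde\Omega_2$. By continuity it is the identity on the part of $\{\chi>0\}$ in the diamonds, and $\alpha=1$, $d\alpha=0$ there. So $\Phi$ maps $M_1^\circ\cap\tilde\Omega_1$ onto $M_2^\circ\cap\tilde\Omega_2$.

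The set $\Omega_j$ consists of the inner points of timelike curves from $\mu(0)$ to $\mu(1)$ which lie in $M_j^\circ$ apart from their endpoints. Therefore $\Phi(\Omega_1)=\Omega_2$. Comparing the terms of degree $m$ and of degree $1$ in \eqref{eq_gauge}, with the help of \eqref{eq_conf}, gives \eqref{eq_concl}. If $a_1=a_2=1$, then $\alpha=1$ unless $m=(n+3)/(n-1)$. For $m\ge4$ this happens only when $(n,m)=(2,5)$. \qed

\appendix
\section{Well-posedness of the forward problem}\label{app}

Let $V\in C^\infty(M)$ be complex valued, and let $d\ge0$. Let $h\in H^d_{\rm loc}(M)$ and $f\in H^{d+1}_{\rm loc}(\p M)$ vanish for $t<T_0$. By \cite[Theorem 24.1.1]{Ho} there is a unique $w\in H^{d+1}_{\rm loc}(M)$, vanishing for $t<T_0$, such that
\[
(\Box_g+V)w=h,\qquad w|_{\p M}=f.
\]
No convexity is required. The solution operator is bounded on $\{t<T\}$, uniformly for $V$ in bounded subsets of $C^\infty$.

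If $h$ and $f$ vanish in $I^-(K)$, with $K$ compact, then so does $w$. This follows from the energy identity in $\{t<\tau(x)\}$. The flux through the achronal Lipschitz graph of $\tau$ has the favorable sign, and the flux through $\p M$ vanishes because $\p_tw=0$ there.

For $d>(n+1)/2$, the space $H^d(\{T_0<t<T\})$ is an algebra. The implicit function theorem in complex Banach spaces then shows that \eqref{eq_bdy} and \eqref{eq_int} have a solution $u\in H^{d+1}$ for $t<T$, for all data in a small ball, and that it depends holomorphically on the data. It is unique among bounded solutions of finite energy, by the energy estimate. For smooth data, repeated use of the linear result shows that $u$ is smooth. It also shows that $u$ is holomorphic with values in every $H^k$ on finite dimensional families of smooth data.

\end{document}
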